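\documentclass[a4paper,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\tg}{\tilde g}
\newcommand{\tM}{\tilde M}

\title{Canonical smoothing of non-collapsed limit spaces via Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Ricci flow on a closed $3$-manifold with Ricci curvature bounded from below is determined by the metric space it comes out of, however singular that space is. The same holds in every dimension under a lower bound on the sectional curvature or a PIC1 lower bound, and for complete non-collapsed flows with $c/t$ curvature decay. Consequently, uniformly non-collapsed three-dimensional Ricci limit spaces and PIC1 limit spaces have a canonical smoothing, which depends continuously on the space. The main new tool is a maximum principle which keeps the differential of a harmonic map heat flow in the convex hull of $SO(n)$.
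\end{abstract}

\section*{Introduction}

Ricci flow smooths out many non-collapsed limits of manifolds with curvature bounded from below \cite{Sim12,ST21,BCW19,Lai19,Hoc19}. The flow is obtained as a subsequential limit, so one has to ask whether it depends on anything besides the limit space. All manifolds below are connected, and initial data are understood as in \cite{Ric18}.

\begin{dfn}
A complete Ricci flow $(M,g(t))_{t\in(0,T]}$ has \emph{metric initial condition} $(X,d)$ if, as $t\to0$, its distance functions $d_t$ converge locally uniformly to a distance $d_0$ for which $(M,d_0)$ is isometric to $(X,d)$.
\end{dfn}

Richard \cite{Ric18} proved that a flow on a closed surface with curvature bounded from below is determined by its metric initial condition. We extend this to all dimensions. Let $\mathrm I$ be the curvature tensor of the unit sphere. For $n\geq4$, the cone $C_{\mathrm{PIC1}}$ consists of the curvature tensors with
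\[R_{1313}+\lambda^2R_{1414}+R_{2323}+\lambda^2R_{2424}-2\lambda R_{1234}\geq0\]
for all orthonormal four-frames and $\lambda\in[0,1]$. For $n=3$ it is the cone $\Ric\geq0$.

\begin{thm}\label{closed}
Let $(M_1,g_1(t))$ and $(M_2,g_2(t))$, $t\in(0,T]$, be Ricci flows on closed $n$-manifolds with the same metric initial condition. Assume that, for some constant $K$, each flow satisfies one of the following bounds for all $t\in(0,T]$:
\begin{enumerate}[(a)]
\item $n=3$ and $\Ric\geq-K$;
\item $\sec\geq-K$;
\item $\Rm+K\,\mathrm I\in C_{\mathrm{PIC1}}$.
\end{enumerate}
Then every isometry $\ph:M_1\to M_2$ of the initial distances is a diffeomorphism, and $g_1(t)=\ph^*g_2(t)$ for all $t$.
\end{thm}

Neither an upper curvature bound nor any regularity of the initial space is assumed. The three cases are instances of a single condition. For $n\geq3$ we write $\Ric_2\geq-K$ if
\[\sec(u,v)+\sec(u,w)\geq-2K\qquad\text{for all orthonormal }u,v,w.\]
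For $n=2$ the notation means $\sec\geq-K$. Each of (a), (b), (c) implies $\Ric_2\geq-K$ (with $K\geq0$), which in turn implies $\Ric\geq-(n-1)K$.

\begin{thm}\label{main}
Let $(M_1,g_1(t))$ and $(M_2,g_2(t))$, $t\in(0,T]$, be complete Ricci flows with the same metric initial condition. Assume that for some constants $K$ and $c$ both satisfy
\[\Ric_2\geq-K,\qquad|\Rm|\leq c/t,\qquad\inj(g_i(T))>0.\]
Then the conclusion of Theorem \ref{closed} holds.
\end{thm}

Here is the idea of the proof. A stability estimate shows that two flows which are close at the scale $\sqrt t$, for arbitrarily small $t$, are equal. If the flows differ, we can therefore follow their discrepancy backwards in time to a point of $X$. Blowing up there gives two different flows with $\Ric_2\geq0$ coming out of one metric cone. We compare these by harmonic map heat flow. Without a sign on the sectional curvature, the maximum principle does not preserve the class of $1$-Lipschitz maps. We show that it does preserve the smaller class of maps whose differential lies in the convex hull of $SO(n)$. An initial map in this class is built from the dilations of the cone, by shrinking a neighbourhood of the vertex very gradually. Far from the vertex the flows nearly split off a line, and we use induction on the dimension.

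\begin{cor}\label{cor}
Let $n\geq3$ and let $(X,d,p)$ be the pointed Gromov--Hausdorff limit of complete $n$-manifolds $(M_i,g_i,p_i)$ with $\Rm+\mathrm I\in C_{\mathrm{PIC1}}$ and with all unit balls of volume at least $v>0$. (For $n=3$ the curvature condition is $\Ric\geq-2$.)
\begin{enumerate}[(i)]
\item For some $T>0$ there is exactly one Ricci flow $(M,g(t))_{t\in(0,T]}$ with metric initial condition $X$ which satisfies the bounds of Theorem \ref{main}. Thus $X$ has a canonical smooth structure, and its isometries are smooth and preserve every $g(t)$.
\item The Ricci flows starting from $(M_i,g_i,p_i)$ given by Theorem \ref{exist} converge smoothly to this flow on $(0,T]$, without passing to a subsequence.
\item If $X$ is compact, then $M_i$ is diffeomorphic to $M$ for all large $i$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{exist}, Hamilton's compactness theorem and \eqref{dist}, every subsequence of these flows has a further subsequence converging to a pointed flow with metric initial condition $(X,p)$ and with the bounds of Theorem \ref{main}. That theorem says that there is only one such flow, which gives (i) and (ii). Smooth convergence to a closed manifold gives (iii).
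\end{proof}

Let us compare with earlier work. For surfaces, the theory now covers much rougher data than in \cite{Ric18}; see \cite{TY23,DGGZ25,FR26}. In higher dimensions, Deruelle, Schulze and Simon \cite{DSS22} compared flows with the same initial space and proved exponential closeness for Reifenberg spaces with bi-Lipschitz distance charts. Flower \cite{Flo26} proved uniqueness when $\sec\geq-1$ and the initial space is uniformly Reifenberg, and deduced a smooth structure and diffeomorphism stability for Reifenberg PIC2 limit spaces. The strongest results known to us are those of Flower, Lee and Schulze \cite{FLS26}. Assuming $|\Rm|\leq c/t$, they prove uniqueness when $\sec\geq0$. They also treat closed flows with a PIC2 lower bound whose initial data are smooth outside a closed null set and weakly PIC2 near that set. Theorem \ref{main} contains these uniqueness theorems. (An open manifold with bounded nonnegative curvature has positive injectivity radius \cite{Sha76}.)

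Several of our tools come from these papers and their predecessors. The strategy of producing a $1$-Lipschitz harmonic map heat flow, and of showing by Busemann functions and volume that it is an isometry, is that of \cite{FLS26}, which builds on \cite{BB15}. Lemma \ref{linear} is a variant of the weak stability theorem of Chan, Lavoyer and Lee \cite{CLL26}, which extends work of Chan, Lai and Lee. We need a weaker curvature hypothesis and an $L^2$ norm on the right-hand side, and we give a different proof. The operator $\partial_t-\Delta-\scal$ used there goes back, in this context, to \cite{BCW19}. Lemma \ref{split} is due to Hochard \cite{Hoc19}; see also \cite{DSS22}.

Some lower curvature bound is necessary, since without one uniqueness fails for the Euclidean plane \cite{TY21}. In dimension three, Theorem \ref{closed} thus has the natural hypothesis. For $n\geq4$ we neither prove nor disprove uniqueness under a lower bound on the Ricci curvature alone. We also do not know whether the $c/t$ bound can be dropped for closed flows with only $\Ric_2\geq-K$.

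Section \ref{s1} recalls the existence theory and reduces Theorem \ref{closed} to Theorem \ref{main}. Section \ref{s2} treats nearby flows, Section \ref{s3} treats cones, and Section \ref{s4} finishes the proof. The appendix collects standard facts on maps between Ricci flows.

\section{Existence and a priori estimates}\label{s1}

\begin{thm}[\cite{ST21} for $n=3$, \cite{Lai19,Hoc19}]\label{exist}
For $n\geq3$ and $v>0$ there are $T,K,c,v'>0$ with the following property. Any complete $n$-manifold with $\Rm+\mathrm I\in C_{\mathrm{PIC1}}$ whose unit balls have volume at least $v$ is the initial metric of a complete Ricci flow on $[0,T]$ with $\Rm+K\,\mathrm I\in C_{\mathrm{PIC1}}$, $|\Rm|\leq c/t$, and unit balls of volume at least $v'$.
\end{thm}

The next statement shows that Theorem \ref{main} implies Theorem \ref{closed}.

\begin{prop}\label{decay}
A flow as in Theorem \ref{closed} satisfies $|\Rm|\leq c/t$ for some $c$.
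\end{prop}

In case (b) we need a version of \cite[Proposition 11.4]{Per02} for nonnegative sectional curvature. We follow Perelman's scheme, with an integral estimate of Petrunin in place of the Harnack inequality.

\begin{lem}\label{ancient}
Let $(M^n,g(t))_{t\leq0}$ be a complete ancient Ricci flow with bounded curvature and $\sec\geq0$. If $\vol_tB_t(x,r)\geq vr^n$ for some $v>0$ and all $x,r,t$, then the flow is flat.
\end{lem}

\begin{proof}
For $n\leq3$ this is Perelman's result. Let $n\geq4$ and argue by induction. Fix $o\in M$, and let $C(Z)$ be the asymptotic cone of $g(0)$. Distances and volumes are nonincreasing in time.

\emph{Step 1. For every $\eps>0$ there is $\tau>0$ such that $d_t\leq d_0+\eps r$ on $\Omega=B_t(o,r)$ whenever $-\tau r^2\leq t\leq0$.}
For $\sigma\in[t,0]$ we have $\Omega\subset B_\sigma(o,r)$, and $\int_{B_\sigma(o,2r)}\scal\,dv_\sigma\leq C(n)r^{n-2}$ by \cite{Pet08}. Hence $\vol_t\Omega-\vol_0\Omega\leq C\tau r^n$. Almost everywhere, $-\partial_\sigma d_\sigma(x,y)$ is at most the integral of $\scal$ along the minimizing geodesic from $x$ to $y$. The segment inequality \cite[Theorem 2.11]{CC96} and $dv_0\leq dv_\sigma$ give
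\[\iint_{\Omega\times\Omega}(d_t-d_0)\,dv_0\,dv_0\leq C\tau r^{2n+1}.\]
Since $0\leq d_t-d_0\leq2r$, the same bound holds with $dv_t$ in place of $dv_0$. The integrand is $2$-Lipschitz for $d_t$ in each variable. So if it exceeds $\eps r$ somewhere, then $v^2\eps^{2n+1}\leq C\tau$. This proves the claim. By connectedness it also gives $B_0(o,r/2)\subset\Omega$ when $\eps<1/2$.

\emph{Step 2. There is $\tau>0$ such that, for large $r$, we have $|\Rm|\leq\tau^{-1}r^{-2}$ on $\{r\leq d_0(o,\cdot)\leq2r\}\times[-\tau r^2,0]$.}
Otherwise there are $r_j\to\infty$ and points $(x_j,t_j)$ in the corresponding annuli with $t_j=o(r_j^2)$ and $A_j^4:=r_j^2|\Rm|(x_j,t_j)\to\infty$. Move repeatedly to points of four times larger curvature, until reaching $(y_j,s_j)$ such that, with $Q_j=|\Rm|(y_j,s_j)$,
\[|\Rm|\leq4Q_j\quad\text{on }B_0(y_j,A_jQ_j^{-1/2})\times[s_j-A_j^2/Q_j,s_j].\]
Summing geometric series gives $d_0(x_j,y_j)=o(r_j)$ and $s_j=o(r_j^2)$. The flows rescaled by $Q_j$ at $(y_j,s_j)$ subconverge to a nonflat flow satisfying the hypotheses of the lemma.

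Fix $t\leq0$. By Step 1, $(M,r_j^{-2}g(s_j+t/Q_j),o)$ converges to $C(Z)$, and $y_j$ subconverges to an interior point of a ray. So $y_j$ is the vertex of a hinge with sides of length comparable to $r_j$ and comparison angle tending to $\pi$. By Toponogov's theorem, the time $t$ slice of the limit flow contains a line, and hence splits. By uniqueness of Ricci flow \cite{CZ06}, the spaces of parallel gradient fields increase with $t$. They are nonzero, so they have a common nonzero element. The limit flow thus splits off a line, contradicting the induction hypothesis.

\emph{Step 3.} By Step 2 the annulus $\{1<r<2\}$ in $C(Z)$ is smooth, and is the final slice of a Ricci flow with $\sec\geq0$. On this slice the field $\xi=r\partial_r$ satisfies $\nabla\xi=\id$ and $\Rm(\xi,\cdot,\cdot,\cdot)=0$. Differentiating $\Ric(\xi,\cdot)=0$ twice gives $(\Delta\Ric)(\xi,\xi)=2\scal$, and so $(\partial_t\Ric)(\xi,\xi)=2\scal$. The left side is nonpositive, because $\Ric\geq0$ at earlier times. Hence the annulus is flat and $Z$ is a spherical space form.

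The function $d_0(o,\cdot)$ has no critical points outside a compact set, so the end of $M$ is homeomorphic to $Z\times\R$. Euclidean volume growth forces the soul of $M$ to be a point. Thus $M$ is diffeomorphic to $\R^n$, which is simply connected at infinity, and $Z$ is the round sphere. By Bishop--Gromov, $g(0)$ is flat. The same argument applies at every time.
\end{proof}

\begin{proof}[Proof (of Proposition \ref{decay})]
The diameters are bounded because $d_t$ converges. The volumes are bounded from below because $\scal$ is. By Bishop--Gromov, all balls of radius $r\leq1$ have volume at least $vr^n$, for some $v>0$. Suppose that $\max_{M\times[s,T]}(t-s)|\Rm|$ is unbounded as $s\to0$. Rescaling at maximum points produces a nonflat ancient flow with bounded curvature and Euclidean volume growth. In case (b) it has $\sec\geq0$, and so it does in dimension three \cite[Corollary 2.4]{Che09}. This contradicts Lemma \ref{ancient}. In case (c) with $n\geq4$ it is weakly PIC1, which is impossible by \cite[Lemma 4.2]{BCW19}.
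\end{proof}

We now set up the proof of Theorem \ref{main}. A complete flow with $\Ric\geq-(n-1)K$, $K\geq0$, and $|\Rm|\leq c/t$ satisfies
\begin{equation}\label{dist}
d_s-C\sqrt{t-s}\leq d_t\leq e^{(n-1)K(t-s)}d_s\qquad(0\leq s\leq t),
\end{equation}
and $d_0$ induces the manifold topology \cite[Lemma 3.1]{ST21}. Unless we say otherwise, $C$ denotes constants depending only on $n$ and $c$.

\begin{dfn}
A complete Ricci flow on $(0,T]$ is \emph{admissible} if
\[\Ric_2\geq-K,\qquad|\Rm|\leq c/t,\qquad\inj\geq\sqrt{t/c},\qquad0\leq n^2KT\leq1.\]
It is \emph{nonnegative} if these bounds hold on $(0,\infty)$ with $K=0$. A \emph{pair over $X$} consists of two admissible flows $(M,g(t))$ and $(\tM,\tg(t))$ with the same constants, together with isometries identifying $(M,d_0)$ and $(\tM,\tilde d_0)$ with $X$. The pair is \emph{trivial} if $d_t=\tilde d_t$ for all $t$.
\end{dfn}

The two smooth structures on $X$ may differ a priori. If the pair is trivial, the identity is a smooth isometry by Myers--Steenrod.

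It suffices to prove that \emph{every pair is trivial}. Indeed, under the hypotheses of Theorem \ref{main} we have $B_T(x,1)\subset B_t(x,1+C\sqrt T)$ and $dv_T\leq e^{n(n-1)KT}dv_t$. So the volumes of unit balls are bounded from below uniformly in $t$. By \cite{CGT82}, both flows are admissible on a shorter time interval, with a larger $c$. Equality on that interval extends to $(0,T]$ by \cite{CZ06}.

Admissible flows satisfy Shi's estimates $|\nabla^k\Rm|\leq C_kt^{-1-k/2}$, and
\begin{equation}\label{vol}
\vol_sB_s(x,r)\leq Cr^ne^{(n-1)\sqrt Kr},\qquad\int_Me^{-d_s(x,\cdot)/\sqrt t}\,dv_s\leq Ct^{n/2}\qquad(s,t\leq T).
\end{equation}
We measure the discrepancy of a pair by the scale invariant quantity
\[\delta(x,t)=t^{-1/2}\max\bigl\{|d_t(y,z)-\tilde d_t(y,z)|:\ y,z\in\overline B_t(x,\sqrt t)\bigr\}.\]

\begin{lem}\label{compact}
Consider pairs over pointed spaces $(X_j,x_j)$, with the same $c$ and with $T_j\to\infty$. A subsequence converges to a nonnegative pair over a pointed Gromov--Hausdorff limit $(X,x)$, in the following sense. There are embeddings $\iota_j$ and $\tilde\iota_j$ realizing smooth pointed convergence of the first and of the second flows, and $\tilde\iota_j^{-1}\iota_j\to\id_X$ locally uniformly. In particular $\delta_j(\iota_jy,t)\to\delta(y,t)$ locally uniformly.
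\end{lem}

\begin{proof}
Apply Hamilton's compactness theorem to both sequences, noting that $K_j\to0$. By \eqref{dist}, $\iota_j$ and $\tilde\iota_j$ are Gromov--Hausdorff approximations for the initial distances as well. So $\tilde\iota_j^{-1}\iota_j$ subconverges to an isometry of the two initial limit spaces, which we use to identify them.
\end{proof}

\section{Uniqueness of nearby flows}\label{s2}

\begin{prop}\label{gap}
There is $\delta_0(n,c)>0$ such that a pair is trivial if $\sup_X\delta(\cdot,s)\leq\delta_0$ for a sequence of times $s\to0$.
\end{prop}

We write $K_{ij}=R_{ijij}$ for sectional curvatures in an orthonormal frame, and $\Rm[h]_{ij}=R_{ikjl}h_{kl}$. For weakly PIC1 tensors, the second inequality below is in \cite[Section 2]{CLL26}, where it is credited to Zhao and Zhu for $n\geq4$.

\begin{lem}\label{alg1}
If $\Ric_2\geq0$, then $|\Rm|\leq C(n)\scal$, and $2\langle\Rm[h],h\rangle\leq\scal|h|^2$ for all symmetric $h$.
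\end{lem}

\begin{proof}
Let $n\geq3$. The scalar curvature is a positive combination of the nonnegative sums $K_{ij}+K_{ik}$, and $2K_{12}=(K_{12}+K_{13})+(K_{21}+K_{23})-(K_{31}+K_{32})$. This gives the first inequality.

Diagonalize $h$ and put $w_{ij}=|h|^2-2h_ih_j\geq0$. Then
\[\scal|h|^2-2\langle\Rm[h],h\rangle=2\sum_{i<j}K_{ij}w_{ij},\qquad w_{ik}+w_{jk}-w_{ij}\geq(h_i+h_j-h_k)^2.\]
The first identity also settles $n=2$. If $K_{ij}<0$, then $K_{ik},K_{jk}\geq|K_{ij}|$ for all $k\neq i,j$, so
\[|K_{ij}|w_{ij}\leq\frac1{n-2}\sum_{k\neq i,j}(K_{ik}w_{ik}+K_{jk}w_{jk}).\]
The index pairs with $K_{ij}<0$ are disjoint. When we sum over them, each nonnegative term therefore occurs at most twice, and at most once if $n=3$. Hence $\sum K_{ij}w_{ij}\geq0$.
\end{proof}

\begin{lem}\label{linear}
There is $\eps_0(n,c)>0$ with the following property. Let $g(t)$ be admissible and $0<s<T'\leq T$. Let $h$ be a symmetric $2$-tensor on $M\times[s,T']$ such that
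\begin{equation}\label{heq}
\partial_th=\nabla_i(a^{ij}\nabla_jh)+2\Rm[h]-\Ric\circ h-h\circ\Ric+\mathcal Q,
\end{equation}
where $h$, $a$ and their derivatives are bounded, $|a-g^{-1}|\leq\eps_0$, and $|\langle\mathcal Q,h\rangle|\leq\eps_0(|\nabla h|^2+|\Rm||h|^2)$. Then $|h|\leq C\sup_M|h(s)|$, and for $t_0\in[2s,T']$ and $x_0\in M$,
\begin{equation}\label{L2}
|h|^2(x_0,t_0)\leq Ct_0^{-n/2}\int_M|h(s)|^2e^{-d_s(x_0,\cdot)/\sqrt{t_0}}\,dv_s.
\end{equation}
\end{lem}

\begin{proof}
Put $P=\scal+n(n-1)K\geq0$. The Ricci terms in \eqref{heq} cancel against the evolution of the norm. Lemma \ref{alg1}, applied to $\Rm+K\,\mathrm I$, gives
\begin{equation}\label{norm}
\partial_t|h|^2\leq\dv(a\nabla|h|^2)-(2-4\eps_0)|\nabla h|^2+\bigl((2+C\eps_0)P+CK\bigr)|h|^2.
\end{equation}
Since $P+K\leq C/t$, the maximum principle gives the sup bound on $[s,2s]$. For later times it follows from \eqref{L2} and \eqref{vol}. It remains to prove \eqref{L2}.

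\emph{A cutoff.} Let $\varrho$ solve $\partial_t\varrho=\Delta\varrho$ with $\varrho(s)=d_s(x_0,\cdot)$. Along Ricci flow we have $(\partial_t-\Delta)|\nabla\varrho|^2=-2|\nabla^2\varrho|^2$, so $|\nabla\varrho|\leq1$. Interior estimates give $|\nabla^2\varrho|\leq C(t-s)^{-1/2}$, and hence $|\varrho-\varrho(s)|\leq C\sqrt{t-s}$. On $[s,t_0]$ the function $\zeta=e^{-\varrho/\sqrt{t_0}}$ therefore satisfies
\[|\nabla\zeta|\leq t_0^{-1/2}\zeta,\qquad|\partial_t\zeta|+|\Delta\zeta|+(K+t_0^{-1})\zeta\leq m\zeta,\qquad m(t)=\frac C{\sqrt{t_0(t-s)}}.\]
Note that $\int_s^{t_0}m\leq C$. By \eqref{vol}, $\zeta$ is integrable, which justifies the integrations by parts below. By \eqref{dist}, $\zeta\geq1/C$ on the cylinder $\mathcal C=B_{t_0}(x_0,\sqrt{t_0})\times[t_0/2,t_0]$. The flow has bounded geometry at scale $\sqrt{t_0}$ on $\mathcal C$, so Moser's mean value inequality holds there.

\emph{A bounded weight.} Let $u\geq1$ be the bounded solution of $\partial_tu=\Delta u+Pu$ with $u(s)=1$. Then
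\[\frac d{dt}\int u\zeta\,dv=\int u\bigl(\partial_t\zeta+\Delta\zeta+n(n-1)K\zeta\bigr)dv\leq Cm\int u\zeta\,dv,\]
so $\int u\zeta\,dv\leq Ct_0^{n/2}$ on $[s,t_0]$. The mean value inequality gives $u(x_0,t_0)\leq C$. The point $(x_0,t_0)$ was arbitrary, and $u\leq C$ on $[s,2s]$ by the maximum principle. Hence $1\leq u\leq L$ everywhere, with $L=L(n,c)$.

\emph{The energy.} On $[1,L]$ set $\Theta(u)=u-\frac12-\frac{u^2}{4L^2}\geq\frac14$ and $\Psi=1/\Theta$. Then
\begin{equation}\label{psi}
\Psi\Psi''-2\Psi'^2=-\Theta''/\Theta^3>0,\qquad u\Psi'+\Psi=(\Theta-u\Theta')/\Theta^2<0.
\end{equation}
Let $E=\int|h|^2\Psi(u)\zeta\,dv$, and write $\alpha=|\nabla h|$ and $\beta=|h||\nabla u|$. We differentiate $E$, using \eqref{norm} and $\partial_tdv=-\scal\,dv$, and integrate the two second order terms by parts. This gives
\begin{align*}
E'\leq{}&\int\Bigl(-2\Psi\alpha^2+4|\Psi'|\alpha\beta-\Psi''\beta^2+(u\Psi'+\Psi)P|h|^2\Bigr)\zeta\,dv\\
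&+C\int\Bigl(\eps_0(\alpha^2+\beta^2+P|h|^2)+t_0^{-1/2}|h|(\alpha+\beta)+m|h|^2\Bigr)\zeta\,dv.
\end{align*}
By \eqref{psi}, the first bracket is at most $-\theta(\alpha^2+\beta^2+P|h|^2)$ for some $\theta(L)>0$. For small $\eps_0$, Young's inequality yields $E'\leq CmE$. Thus $E\leq CE(s)$ on $[s,t_0]$. The mean value inequality on $\mathcal C$, applied to \eqref{norm}, gives \eqref{L2}.
\end{proof}

\begin{lem}\label{measure}
For any pair, any bounded set $B\subset X$ and any $\eta>0$, the $g(s)$-volume of $E_s=\{x\in B:\delta(x,s)\geq\eta\}$ tends to $0$ as $s\to0$.
\end{lem}

\begin{proof}
Define $P$ and $\tilde P$ as above for the two flows. We claim that there is $\Lambda$ such that, for $s\leq T/\Lambda$ and $x\in E_s$,
\[\int_0^s\int_{B_0(x,\Lambda\sqrt s)}(P\,dv_t+\tilde P\,d\tilde v_t)\,dt\geq s^{n/2}/\Lambda.\]
Otherwise, rescaling and Lemma \ref{compact} give a nonnegative pair with $\delta(x,1)\geq\eta$ in which both flows are scalar flat for $t\leq1$. They are then Ricci flat, so $d_1=d_0=\tilde d_1$, a contradiction.

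Choose a maximal $\sqrt s$-separated subset of $E_s$ for $d_0$. The balls of radius $\sqrt s$ around its points cover $E_s$, and each has $g(s)$-volume at most $Cs^{n/2}$. By Bishop--Gromov, the balls of radius $\Lambda\sqrt s$ have bounded overlap. So for a fixed bounded set $B'$ and small $s$,
\[\vol_sE_s\leq C(\Lambda)\int_0^s\int_{B'}(P\,dv_t+\tilde P\,d\tilde v_t)\,dt.\]
The same integral over $(0,T]$ is finite, because $\frac d{dt}\vol_tB'=-\int_{B'}\scal\,dv_t$ and $\vol_tB'$ is bounded, and likewise for $\tg$. Hence the right side tends to $0$.
\end{proof}

\begin{proof}[Proof (of Proposition \ref{gap})]
Let $s$ be one of the given times. Apply Lemma \ref{mollify}, with $\rho=\rho_0$, to the identity map $(M,g(s)/s)\to(\tM,\tg(s)/s)$. This is possible if $\delta_0\leq\rho_0$. We obtain a smooth map $F_s$ with $d_0(F_s(x),x)\leq C\sqrt s$ and
\begin{equation}\label{omega}
|F_s^*\tg(s)-g(s)|(x)\leq\omega(\delta(x,s)),
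\end{equation}
where $\omega$ depends only on $n$ and $c$, and $\omega(\delta)\to0$ as $\delta\to0$. Indeed, along any sequence of examples with $\delta(x,s)\to0$, the identity maps subconverge on the rescaled unit balls around $x$ to an isometric embedding. So \eqref{omega} follows from parts (ii) and (iii) of that lemma.

Let $F_t$, $t\geq s$, be the harmonic map heat flow starting from $F_s$. As long as $F_t^*\tg(t)-g(t)$ is uniformly small, $F_t$ is a covering map homotopic to the identity, and hence a diffeomorphism. By Theorem \ref{hmhf}, the tensor $h=(F_t)_*g(t)-\tg(t)$ then satisfies the hypotheses of Lemma \ref{linear} on the background $\tg(t)$. That lemma gives $|h|\leq C\omega(\delta_0)$, where we take $\omega$ nondecreasing. If $\delta_0$ is small, a continuity argument shows that $F_t$ exists on $[s,T]$, with this bound and with $d_0(F_t(x),x)\leq C\sqrt t$.

Now let $s\to0$. By \eqref{omega} and Lemma \ref{measure}, $h(s)$ tends to $0$ in $L^2$ on bounded sets. It is uniformly bounded, so by \eqref{vol} the right side of \eqref{L2} tends to $0$ for each fixed $(x_0,t_0)$. The maps $F_t$ therefore subconverge smoothly to a harmonic map heat flow on $(0,T]$ consisting of local isometries. Local isometries are harmonic, so the limit does not depend on $t$. It moves points by at most $C\sqrt t$ for every $t$, so it is the identity.
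\end{proof}

\section{Uniqueness for cones}\label{s3}

\begin{prop}\label{cone}
Let $n\geq2$ and suppose that all pairs of dimension $n-1$ are trivial. Then every nonnegative pair of dimension $n$ over a metric cone is trivial.
\end{prop}

The induction hypothesis enters through Hochard's splitting theorem. We include a proof, because we need the splitting of the flow to agree with that of $X$.

\begin{lem}\label{split}
Let $g(t)$ be a nonnegative flow with $(M,d_0)=\R\times Y$, and let $b$ be the first coordinate. Then $g(t)=db^2+g'(t)$ on $\R\times Y$, where $g'(t)$ is a nonnegative flow with metric initial condition $Y$. Moreover $\sec\geq0$.
\end{lem}

\begin{proof}
Let $\gamma(a)=(a,y_0)$ and fix $s>0$. Let $b^\pm$ be subsequential limits of $a-d_s(\cdot,\gamma(\pm a))$ as $a\to\infty$. These functions are $1$-Lipschitz and subharmonic for $g(s)$, and $\pm b\leq b^\pm\leq\pm b+C\sqrt s$ by \eqref{dist}. Under the heat semigroup of the fixed metric $g(s)$, the function $b^+$ increases, remains $1$-Lipschitz, and stays below $-b^-+2C\sqrt s$. So it converges to a harmonic function $f_s$ with $|\nabla f_s|\leq1$ and $|f_s-b|\leq C\sqrt s$.

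The function $w=1-|\nabla f_s|^2\geq0$ satisfies $\Delta w\leq-2|\nabla^2f_s|^2$. As $\gamma$ is $1$-Lipschitz for $d_s$, there is $x_s\in\gamma([0,1])$ with $w(x_s)\leq C\sqrt s$. The heat kernel of $g(s)$ is bounded from below by the Euclidean one \cite{CY81}. Hence
\[\int_M(1+d_s(x_s,\cdot))^{-n}|\nabla^2f_s|^2\,dv_s\leq Cw(x_s)\leq C\sqrt s.\]
Evolve $f_s$ from time $s$ by the heat equation along the flow. The solution is $1$-Lipschitz and stays within $C\sqrt t$ of $b$. Its Hessian solves \eqref{heq} with $a=g^{-1}$ and $\mathcal Q=0$, so by \eqref{L2} it tends to $0$ at each positive time as $s\to0$. A subsequential limit is a solution of the heat equation with zero Hessian. It is therefore independent of time, and equal to $b$.

Thus $b$ is smooth, and $\nabla b$ is parallel with $|\nabla b|\leq1$. Looking along $\gamma$ gives $|\nabla b|=1$. Since $\Ric(\nabla b)=0$, the field $\nabla b$ does not depend on $t$. Its integral curves are $1$-Lipschitz for $d_0$ and $b$ grows at unit rate along them, so they are the lines $\R\times\{y\}$. This gives the splitting. Finally, for orthonormal $u,v$ tangent to $Y$ we have $\sec(u,v)=\sec(u,v)+\sec(u,\nabla b)\geq0$.
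\end{proof}

We come to the maximum principle. For a linear map $A$ between oriented Euclidean spaces of dimension $n\geq3$, let $\|A\|$ be the operator norm, and set
\[N(A)=\max\Bigl\{\|A\|,\ \frac1{n-2}\max_O\tr(AO)\Bigr\}.\]
Here $O$ runs over the \emph{orientation reversing} isometries from the target to the domain. For $n=2$ set $N(A)=\|A\|$. Thus $N$ is the maximum of the linear forms $\langle Av,w\rangle$, with $|v|=|w|=1$, and $\tr(AO)/(n-2)$. It is sublinear, $\|A\|\leq N(A)\leq3\|A\|$, and $N(\id)=1$. For $n\geq3$ the set $\{N\leq1\}$ is the convex hull of $SO(n)$ \cite{SPW15}, although we will not use this fact.

\begin{lem}\label{alg2}
Let $\Rm$ be an algebraic curvature tensor on the target. Suppose that $N(A)=1$, and that $\ell$ is one of the above linear forms with $\ell(A)=1$.
\begin{enumerate}[(i)]
\item If $\Ric_2\geq0$, then $\ell\bigl(\Rm[AA^T-\id]\,A\bigr)\leq0$.
\item If $\sec\geq0$, then $\ell(\Ric\circ A)\geq0$.
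\end{enumerate}
\end{lem}

\begin{proof}
First let $\ell(A)=\langle Av,w\rangle$. Then $Av=w$, and (ii) is clear. Complete $w$ to an orthonormal eigenbasis of $AA^T$, with eigenvalues $\sigma_k^2$, where $1=\sigma_1\geq\dots\geq\sigma_n\geq0$. The expression in (i) is
\[-\sum_{k\geq2}K_{1k}(1-\sigma_k^2).\]
This settles $n=2$. For $n\geq3$, a suitable $O$ gives $\sigma_1+\dots+\sigma_{n-1}\pm\sigma_n\leq n-2$ for one of the two signs. In either case $1-\sigma_n\leq\sum_{k=2}^{n-1}(1-\sigma_k)$. Since $1+\sigma_n\leq1+\sigma_k$, it follows that
\[1-\sigma_n^2\leq\sum_{k=2}^{n-1}(1-\sigma_k^2).\]
So each of the weights $1-\sigma_k^2$ is at most the sum of the others. At most one $K_{1k}$ is negative, and in that case all the others are at least $|K_{1k}|$. This proves (i).

Now let $\ell(A)=\tr(AO)/(n-2)$. Since $O$ maximizes the trace, $S=AO$ is symmetric, and $AA^T=S^2$. Its eigenvalues satisfy $\mu_i\leq1$ and $\sum\mu_i=n-2$. Write $\mu_i=1-2p_i$, so that $p_i\geq0$ and $\sum p_i=1$. Then
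\[\mu_i+\mu_k=2\sum_{j\neq i,k}p_j,\qquad1-\mu_i\mu_k=2p_k(1-p_i)+2p_i(1-p_k).\]
In an eigenbasis of $S$ we have $\tr(\Ric\circ S)=\sum_{i<k}K_{ik}(\mu_i+\mu_k)$, which gives (ii). For (i),
\begin{align*}
\tr\bigl(\Rm[S^2-\id]\,S\bigr)&=-\sum_{i<k}K_{ik}(\mu_i+\mu_k)(1-\mu_i\mu_k)\\
&=-2\sum_{i,j,k\text{ distinct}}(K_{ij}+K_{ik})\,p_jp_k(1-p_i)\leq0.\qedhere
\end{align*}
\end{proof}

\begin{lem}\label{maxp}
In the setting of Theorem \ref{hmhf}, suppose that both manifolds are oriented and that the target flow has $\Ric_2\geq0$. If $N(dF_s)\leq1$, then $F_t$ exists on $[s,T]$ and $N(dF_t)\leq1$.
\end{lem}

\begin{proof}
Work on a compact time interval on which $F$ exists, so that $A=dF$ is bounded. Let $V(A)$ be the right side of \eqref{Aeq}. At a point where $N=N(A)>1$, choose $\ell$ with $\ell(A)=N$. Extend $\ell$ by radial parallel transport in space, and by the evolving frames in time. Then $\ell(A)$ touches $N(A)$ from below, and by Lemma \ref{alg2}(i),
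\[(\partial_t-\Delta)\ell(A)=\ell(V(A))\leq\ell(V(A/N))+C'(N-1)\leq C'(N-1).\]
Here $C'$ depends on the bounds for $A$ and for the curvature. The maximum principle for bounded subsolutions gives $N\leq1$. In particular $dF$ stays bounded, so the solution continues up to time $T$.
\end{proof}

For the rest of this section we assume the hypothesis of Proposition \ref{cone}. We fix $c$ and a cone $X$ with vertex $o$, radial function $r=d_0(o,\cdot)$ and dilations $D_\lambda$. As $X$ is a contractible manifold, we can orient it. If $g(t)$ is a nonnegative flow coming out of $X$, then so is $\lambda^{-2}D_\lambda^*g(\lambda^2t)$, for the pulled back smooth structure.

When $r(x_j)\to\infty$, the spaces $(X,x_j)$ subconverge to a product $\R\times Y$. The rays of the cone converge to the lines $\R\times\{y\}$, and $r-r(x_j)$ converges to the first coordinate $b$. Lemmas \ref{compact} and \ref{split} and the induction hypothesis give:
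\begin{itemize}
\item[$(*)$] Any sequence of nonnegative pairs over $X$, based at such points $x_j$, subconverges to a trivial pair. Both limit flows equal $g_\infty(t)=db^2+g'(t)$, and $\sec\geq0$.
\end{itemize}

\begin{lem}\label{shrink}
For every $\eps\in(0,\frac15]$ there is $L_\eps$ with the following property. For every nonnegative pair over $X$ there is a smooth map $F:(M,g(1))\to(\tM,\tg(1))$, with all derivatives bounded, such that $N(dF)\leq1+5\eps$ and $d_0(F(x),x)\leq L_\eps$.
\end{lem}

\begin{proof}
\emph{The model maps.} Let $g_\infty$ be as in $(*)$. For $\lambda\in(0,1]$ and $\eps'\in[0,\eps]$, consider
\[S:\bigl(\R\times Y,g_\infty(1)\bigr)\to\bigl(\R\times Y,\lambda^2g_\infty(\lambda^{-2})\bigr),\qquad S(a,y)=((1+\eps')a,y).\]
In evolving orthonormal frames, the differential of the identity from $g_\infty(1)$ to $g_\infty(t)$ solves $\dot A=-\Ric\circ A$. By Lemma \ref{alg2}(ii), it has $N\leq1$ for $t\geq1$. Hence $N(dS)\leq1+3\eps$ and $\|dS\|\leq2$. The Christoffel symbols of $g_\infty(t)$ move with speed at most $Ct^{-3/2}$ and $g_\infty(t)$ is nonincreasing, so $|\nabla dS|\leq C$. These bounds, and the bounds on the geometry of the target, do not depend on $\lambda$. By Lemma \ref{mollify}(iii) we can fix $\rho=\rho(n,c,\eps)\leq\rho_0$ so that all the model maps satisfy
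\begin{equation}\label{model}
N(dS^\rho)\leq1+4\eps.
\end{equation}

\emph{The map.} Let $\lambda_0>0$ be small, depending on $\rho$. Choose a smooth function $\psi:\R\to[\lambda_0,1]$ with $\psi=\lambda_0$ on $(-\infty,1]$, $\psi=1$ near $+\infty$, and $0\leq\psi'\leq\eps\psi$. For large $R$ put
\[f(x)=D_{\psi(\log(r(x)/R))}\,x,\qquad F=f^\rho,\]
where $f$ is mollified as a map from $(M,g(1))$ to $(\tM,\tg(1))$. The map $f$ is the identity outside a bounded set. In view of Lemma \ref{mollify}(i), it suffices to find $R$, independent of the pair, such that $\osc f\leq5\rho$ and $N(dF)\leq1+5\eps$ at every point.

Suppose first that $r(x)\leq R$. By \eqref{dist}, the ball $B_1(x,2\rho)$ has $d_0$-diameter at most $C$, so $f=D_{\lambda_0}$ on it when $R$ is large. Since $\tilde d_1\leq d_0$, we get $\osc f(x)\leq C\lambda_0$, and then $\|dF(x)\|\leq C\lambda_0/\rho$. We fix $\lambda_0$ so small that $\osc f(x)\leq\rho$ and $N(dF(x))\leq1$.

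Suppose now that one of the two required inequalities fails for a sequence of pairs $(g_j,\tg_j)$, radii $R_j\to\infty$, and points $x_j$ with $r(x_j)\geq R_j$. Let $\lambda_j$ and $\eps_j$ be the values of $\psi$ and $\psi'/\psi$ at $\log(r(x_j)/R_j)$. We may assume that $\lambda_j\to\lambda\geq\lambda_0$ and $\eps_j\to\eps'$. Write $f=D_{\lambda_j}\circ S_j$. The map $S_j$ preserves rays, and at bounded distance from $x_j$,
\[r\circ S_j-r(x_j)=(1+\eps_j)(r-r(x_j))+o(1).\]
Apply $(*)$ to the pairs formed by $g_j(t)$ and $\hat g_j(t)=\lambda_j^{-2}D_{\lambda_j}^*\tg_j(\lambda_j^2t)$. The dilation $D_{\lambda_j}$ is an orientation preserving isometry from $\lambda_j^2\hat g_j(\lambda_j^{-2})$ to $\tg_j(1)$. So the maps $f$, based at $x_j$, converge locally uniformly to a model map $S$. The orientations of its domain and target agree, since the embeddings $\tilde\iota_j^{-1}\iota_j$ of Lemma \ref{compact} converge to the identity and so have local degree one. Hence $\limsup\osc f(x_j)\leq4\rho$. By Lemma \ref{mollify}(ii) and \eqref{model}, also $\limsup N(dF(x_j))\leq1+4\eps$. This is a contradiction.
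\end{proof}

\begin{proof}[Proof (of Proposition \ref{cone})]
\emph{Step 1: a $1$-Lipschitz map.} Let $s>0$. We apply Lemma \ref{shrink} to the pair rescaled by $D_{\sqrt s}$. This gives $F_s:(M,g(s))\to(\tM,\tg(s))$ with $N(dF_s)\leq\kappa^{-1}:=1+5\eps$ and $d_0(F_s(x),x)\leq L_\eps\sqrt s$. Take as target the Ricci flow
\[\kappa^2\,\tg\bigl(s+\kappa^{-2}(t-s)\bigr),\qquad t\geq s,\]
for which $N(dF_s)\leq1$. By Lemma \ref{maxp}, the harmonic map heat flow from $F_s$ exists for all time and is $1$-Lipschitz. Let $\eps\to0$, choosing $s=s(\eps)\to0$ with $L_\eps\sqrt s\to0$. By Theorem \ref{hmhf}, a subsequence converges to a harmonic map heat flow $F_t:(M,g(t))\to(\tM,\tg(t))$, $t>0$, with
\[\|dF_t\|\leq1,\qquad d_0(F_t(x),x)\leq C\sqrt t.\]
Exchanging the two flows gives $\tilde F_t:\tM\to M$ with the same properties.

\emph{Step 2: for each $t$, the function $r\circ F_t-r$ tends to $0$ at infinity.} Let $r(x_j)\to\infty$. By $(*)$, the maps $F_t$ based at $x_j$ subconverge to a harmonic map heat flow $F_t^\infty$ from $g_\infty(t)$ to itself. Since $\nabla b$ is parallel, $b\circ F_t^\infty-b$ solves the heat equation. It is bounded by $C\sqrt t$, so it vanishes by the maximum principle. This proves the claim, and the same holds for $\tilde F_t$.

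\emph{Step 3: $F_t$ is a local isometry.} Fix $t$. The map $\Phi=\tilde F_t\circ F_t$ is a smooth $1$-Lipschitz self-map of $(M,g(t))$. It is properly homotopic to the identity, and hence onto. Let $\beta$ be a subsequential limit of $j-d_t(\cdot,\{r\geq j\})$ as $j\to\infty$. By \eqref{dist} we have $r\leq\beta\leq r+C\sqrt t$, so the sets $\Omega_a=\{\beta\leq a\}$ are compact and exhaust $M$.

By Step 2, $\Phi$ maps $\{r\geq j\}$ into an $o(1)$-neighbourhood of that set. As $\Phi$ is $1$-Lipschitz, it follows that $\beta\circ\Phi\geq\beta$. Together with surjectivity, this gives $\Omega_a\subset\Phi(\Omega_a)$. By the area formula, the Jacobian of $\Phi$ has absolute value $1$ almost everywhere on each $\Omega_a$, and hence everywhere. Since $F_t$ and $\tilde F_t$ are both $1$-Lipschitz, all singular values of $dF_t$ equal $1$.

So $F_t$ is a local isometry for every $t$. It is then harmonic, hence independent of $t$, hence the identity.
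\end{proof}

\section{End of the proof}\label{s4}

It remains to locate a point at which to blow up.

\begin{lem}\label{chain}
There is $\Lambda(n,c)$ with the following property. If a pair has $\delta(x,t)\geq\delta_0$ for some $t\leq T/\Lambda$, then there are $t'\leq t/4$ and $x'\in B_0(x,\Lambda\sqrt t)$ with $\delta(x',t')\geq\delta_0$.
\end{lem}

\begin{proof}
Otherwise, take counterexamples with $\Lambda\to\infty$ and rescale them so that $t=1$. Lemma \ref{compact} gives a nonnegative pair with $\delta(x,1)\geq\delta_0$, and with $\delta\leq\delta_0$ on $X\times(0,\frac14]$. This contradicts Proposition \ref{gap}.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{main})]
We show by induction on $n$ that every pair is trivial. In dimension one the flows are static and there is nothing to prove.

Let $n\geq2$ and suppose that a pair over $X$ is not trivial. By Proposition \ref{gap}, there is $(x_0,t_0)$ with $t_0\leq T/\Lambda$ and $\delta(x_0,t_0)\geq\delta_0$. Iterating Lemma \ref{chain} gives points $(x_k,t_k)$ with
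\[\delta(x_k,t_k)\geq\delta_0,\qquad t_{k+1}\leq t_k/4,\qquad d_0(x_k,x_{k+1})\leq\Lambda\sqrt{t_k}.\]
So $x_k$ converges to a point $x_\infty\in X$, and $d_0(x_k,x_\infty)\leq2\Lambda\sqrt{t_k}$.

Rescale the pair by $t_k^{-1}$, with base point $x_\infty$. By Lemma \ref{compact}, a subsequence converges to a nonnegative pair over a tangent cone of $X$ at $x_\infty$. The points $x_k$ subconverge to a point $y$ with $\delta(y,1)\geq\delta_0$, so this pair is not trivial.

On the other hand, $X$ is a non-collapsed limit of the manifolds $(M,g(t))$, whose Ricci curvature is uniformly bounded from below. Every tangent cone of such a space is a metric cone \cite[Theorem 5.2]{CC97}. This contradicts Proposition \ref{cone}.
\end{proof}

Theorem \ref{closed} follows by Proposition \ref{decay}.

\appendix
\section{Facts on maps between Ricci flows}

The first statement gathers the standard theory of the harmonic map heat flow; see \cite{CZ06,HT22} and \cite[Appendix A]{BK22}.

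\begin{thm}\label{hmhf}
Let $(M,g(t))$ and $(\tM,\tg(t))$, $t\in[s,T]$, $s>0$, be complete Ricci flows with $|\nabla^k\Rm|\leq c_kt^{-1-k/2}$ and $\inj\geq\sqrt{t/c_0}$. Let $F_s:M\to\tM$ be smooth, with $dF_s$ and all its derivatives bounded.
\begin{enumerate}[(i)]
\item The equation $\partial_tF=\Delta_{g(t),\tg(t)}F$ has a solution starting from $F_s$, whose derivatives are bounded on compact time intervals. It can be continued as long as $dF$ stays bounded. If $\|dF\|\leq2$, then $|\nabla^kdF|\leq C_k(t-s)^{-k/2}$, where $C_k$ depends only on $n$, $k$ and the constants $c_j$.
\item In orthonormal frames evolving by $\partial_te=\Ric(e)$ in the domain and in the target, $A=dF$ satisfies
\begin{equation}\label{Aeq}
(\partial_t-\Delta)A=\widetilde{\Rm}[AA^T-\id]\,A.
\end{equation}
\item If the $F_t$ are diffeomorphisms, then $\hat g=(F_t)_*g(t)$ solves the Ricci--DeTurck equation with background $\tg(t)$. Where $h=\hat g-\tg$ has $|h|\leq\frac12$, it satisfies \eqref{heq} on that background, with $a=\hat g^{-1}$ and $|\mathcal Q|\leq C(n)(|\nabla h|^2+|\widetilde{\Rm}||h|^2)$.
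\end{enumerate}
\end{thm}

Equation \eqref{Aeq} is the Bochner identity
\[\nabla_tdF=\Delta dF-dF\circ\Ric+\widetilde{\Rm}[AA^T]\,dF.\]
The motion of the domain frame cancels the Ricci term, and that of the target frame adds $-\widetilde{\Ric}\circ dF$. In our applications $\|dF\|\leq2$, so $|\partial_tF|\leq C(t-s)^{-1/2}$. Integrating in time and using \eqref{dist} gives the displacement bound $d_0(F_t(x),F_s(x))\leq C\sqrt t$ used in Sections \ref{s2} and \ref{s3}.

We also use Karcher's mollification \cite{Kar77}. Let $M$ and $\tM$ be complete, with fixed bounds on the curvature and its derivatives and a fixed lower bound on the injectivity radius. Fix a smooth even function $\chi\geq0$, positive at $0$ and supported in $(-1,1)$. For a continuous map $f:M\to\tM$ and $\rho>0$, put
\[\osc f(x)=\sup_{y\in B(x,2\rho)}d(f(x),f(y)).\]
When this is small, let $f^\rho(x)$ be the unique point $p$ near $f(x)$ with
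\begin{equation}\label{com}
\int_{T_xM}\exp_p^{-1}\bigl(f(\exp_xv)\bigr)\,\chi(|v|/\rho)\,dv=0.
\end{equation}

\begin{lem}\label{mollify}
There is $\rho_0\in(0,\frac14)$, depending only on the bounds, such that the following holds if $\rho\leq\rho_0$ and $\osc f(x)\leq5\rho_0$.
\begin{enumerate}[(i)]
\item The map $f^\rho$ is defined and smooth near $x$, with derivatives bounded in terms of $\rho$. Moreover $d(f^\rho(x),f(x))\leq C\osc f(x)$ and $\|df^\rho(x)\|\leq C\osc f(x)/\rho$.
\item If the domains and the targets converge smoothly and $f_j\to f$ uniformly on $B(x,2\rho)$, then $f_j^\rho\to f^\rho$ smoothly near $x$.
\item If $f$ is an isometric embedding on $B(x,2\rho)$, then $f^\rho=f$ near $x$. If $f$ is smooth with $|df|+|\nabla df|\leq L$, then $|df^\rho(x)-df(x)|\leq C(L)\rho$, after parallel transport.
\end{enumerate}
\end{lem}

\begin{proof}
Normalize the measure in \eqref{com} to have mass one. The derivative of the left side in $p$ is then close to $-\id$. After the substitution $y=\exp_xv$, the point $x$ enters only through a smooth kernel, whose $x$-derivative has $L^1$ norm at most $C/\rho$. The implicit function theorem gives (i) and (ii). The first part of (iii) follows from the symmetry $v\mapsto-v$. For the second, differentiate \eqref{com} in $x$, keeping $v$ parallel. The differentials of the exponential maps differ from parallel transport by $O(\rho)$, and $df$ varies by $O(L\rho)$ on $B(x,\rho)$.
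\end{proof}

\end{document}
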